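\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\vx}{\mathbf{x}}\newcommand{\vy}{\mathbf{y}}\newcommand{\vz}{\mathbf{z}}
\newcommand{\vu}{\mathbf{u}}\newcommand{\vv}{\mathbf{v}}\newcommand{\vw}{\mathbf{w}}
\newcommand{\vs}{\mathbf{s}}\newcommand{\vn}{\mathbf{n}}\newcommand{\ve}{\mathbf{e}}
\newcommand{\va}{\mathbf{a}}\newcommand{\vc}{\mathbf{c}}\newcommand{\vq}{\mathbf{q}}
\newcommand{\vxi}{\boldsymbol{\xi}}\newcommand{\veta}{\boldsymbol{\eta}}
\newcommand{\vrho}{\boldsymbol{\rho}}
\newcommand{\bB}{\mathbf{B}}\newcommand{\bD}{\mathbf{D}}\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}\newcommand{\bH}{\mathbf{H}}\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}\newcommand{\bK}{\mathbf{K}}\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bW}{\mathbf{W}}\newcommand{\bZ}{\mathbf{Z}}\newcommand{\bo}{\mathbf{0}}
\newcommand{\bL}{\mathbf{\Lambda}}\newcommand{\bO}{\mathbf{\Omega}}
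\newcommand{\bP}{\mathbf{\Phi}}\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cR}{\mathcal{R}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\cov}{Cov}\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\begin{center}
{\Large\bf Gaussian Multiple Description with Tree-Structured\\[2pt] and General Receivers}\\[10pt]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study $L$ descriptions of a vector Gaussian source under covariance distortion constraints. The entire rate region is determined whenever the sets of descriptions available to the receivers are pairwise nested or disjoint, and it is achieved by jointly Gaussian descriptions. Among families that include the individual receivers, these are exactly the families for which such descriptions are always optimal. For general receivers, we prove that no algorithm decides whether a given rate tuple is achievable, even for a scalar source.
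\end{abstract}

\section{Introduction}

A multiple description encoder represents a source by $L$ messages. Each receiver obtains a prescribed subset of them and must reproduce the source to a prescribed accuracy. For a scalar Gaussian source and $L=2$, Ozarow \cite{Oz} showed that the region of El Gamal and Cover \cite{EGC} is optimal. Inner bounds for larger $L$ appear in \cite{VKG,VAR} and approximations in \cite{TMD}, but exact results have required restrictions on the receivers.

Our starting point is the theorem of Wang and Viswanath \cite{WV}, which gives the sum rate for a vector Gaussian source with $L$ individual receivers and one central receiver. For these receivers, Chen \cite{Chen} found the rate region of a scalar source (see also \cite{ZKO}), and Chen and Wang \cite{CW} found that of a vector source. A hierarchical family of receivers is also treated in \cite{Chen}. Xu, Chen and Wang \cite{XCW} determined the sum rate for every \emph{tree-structured} family, in which any two receivers' sets are nested or disjoint. To our knowledge, the rate region for general trees has remained open, as has the problem with arbitrary receivers.

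We address both questions.
\begin{itemize}
\item We determine the entire rate region for every tree-structured family, in every dimension and for all distortion matrices. This extends \cite{WV,CW,XCW}. We also show that the tree structure is necessary for the optimality of the underlying scheme, provided the individual receivers are present.
\item We show that membership in the rate region is undecidable for general receivers and a scalar source. In particular, no formula of the kind that we obtain for trees covers all families.
\end{itemize}

Our converse uses Ozarow's noisy observations of the source, arranged in Markov chains as in \cite{Chen,TMD,XCW}. With unequal weights on the rates, each description needs its own chain, and the bound involves sets of descriptions that carry no distortion constraint. For individual and central receivers such sets were handled by saddle point arguments \cite{Chen,CW}; see also \cite{SCWL}. Here the chains are read off from an optimal Gaussian scheme, one description at a time, and the unconstrained terms are compared in pairs by an extremal inequality.

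The undecidability theorem is a reduction from Yashfe's theorem \cite{Ya} on almost entropic matroids, which builds on \cite{KY}. Matroids were encoded in lossless coding problems in \cite{DFZ,ESG}, and Li \cite{Li} proved that network coding is undecidable. The new difficulty is that a distortion constraint does not specify \emph{which} information a receiver must decode, whereas the reduction has to be exact.

Section~\ref{sec:main} states the results. Sections~\ref{sec:lower} and~\ref{sec:upper} give matching bounds for trees, and Section~\ref{sec:general} treats the remaining families. Section~\ref{sec:disc} discusses what is left open. Three technical lemmas are proved in the appendices.

Bold lower case letters are column vectors, bold capitals are matrices, and $t$ denotes transposition. The symbols $\succ$ and $\succeq$ denote the positive definite and semidefinite orders. We write $[k]=\{1,\dots,k\}$, $\vu_S=(\vu_l)_{l\in S}$ and $R(S)=\sum_{l\in S}R_l$. Gaussian vectors have mean zero. Logarithms are natural in Sections~\ref{sec:lower} and~\ref{sec:upper} and Appendices~\ref{app:ext} and~\ref{app:step}, and binary in the rest of the proofs.

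\section{Problem Setting and Main Results}\label{sec:main}

\subsection{Problem Setting}

The source $\vx^n=(\vx[1],\dots,\vx[n])$ is i.i.d.\ $\mathcal N(\bo,\bK_x)$, where $\bK_x\succ\bo$ is $N\times N$. A code consists of functions $C_1,\dots,C_L$ of $\vx^n$, where $C_l$ takes $M_l<\infty$ values. For $S\subseteq[L]$, put $\hat\vx_S=\E[\vx^n|C_S]$ and
\[
\bP_S=\frac1n\sum_{i=1}^n\E\big[(\vx[i]-\hat\vx_S[i])(\vx[i]-\hat\vx_S[i])^t\big].
\]
The receivers form a family $\cF$ of nonempty subsets of $[L]$, and each $S\in\cF$ has a distortion matrix $\bD_S\succ\bo$. The rate region $\cR_*$ consists of the tuples $(R_1,\dots,R_L)$ such that, for every $\eta>0$, some code satisfies
\[
\tfrac1n\log M_l\le R_l+\eta\quad(l\in[L]),\qquad \bP_S\preceq\bD_S+\eta\bI\quad(S\in\cF).
\]
The slack in the distortions is immaterial, since it can be removed by using a fine quantizer for a small fraction of the time. The region is closed and convex.

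\subsection{Rate Region for Tree-Structured Receivers}

We use the jointly Gaussian description scheme of \cite{WV}. Let $\vu_l=\vx+\vw_l$, where $(\vw_1,\dots,\vw_L)$ is Gaussian, independent of $\vx$, with covariance $\bK_w\succ\bo$. Call $\bK_w$ \emph{feasible} if $\cov[\vx|\vu_S]\preceq\bD_S$ for all $S\in\cF$. For feasible $\bK_w$, it is known \cite{VKG,WV} that every tuple satisfying
\begin{equation}\label{eq:inner}
R(A)\ \ge\ \sigma(A):=\sum_{l\in A}h(\vu_l)-h(\vu_A|\vx)=\frac12\log\frac{\prod_{l\in A}|\bK_x+\bK_{w_l}|}{|\bK_{w_A}|},\qquad A\subseteq[L],
\end{equation}
is achievable. Let $\cR_G\subseteq\cR_*$ be the closed convex hull of all these tuples.

\begin{theorem}\label{th:tree}
If $\cF$ is tree-structured, then $\cR_*=\cR_G$. Explicitly, given positive weights, label the descriptions so that $\mu_1\ge\dots\ge\mu_L$. Then
\begin{equation}\label{eq:support}
\min_{R\in\cR_*}\sum_{k=1}^L\mu_kR_k=\inf_{\bK_w\ \mathrm{feasible}}\ \sum_{k=1}^L\frac{\mu_k}{2}\log\frac{|\bK_x+\bK_{w_k}|\,|\bK_{w_{[k-1]}}|}{|\bK_{w_{[k]}}|},
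\end{equation}
where an empty determinant equals one.
\end{theorem}

No relation between the order of the weights and the tree is assumed. The next result shows that the hypothesis on $\cF$ is sharp.

\begin{theorem}\label{th:sharp}
If $\cF$ contains all singletons and is not tree-structured, then $\cR_*\ne\cR_G$ for a scalar source and suitable distortions.
\end{theorem}

\subsection{General Receivers}

\begin{theorem}\label{th:undec}
Let the source be scalar with unit variance. There is no algorithm that takes $L$, $\cF$, rational distortions $(d_S)_{S\in\cF}$ and a tuple $R$ of integer rates in bits, and decides whether $R\in\cR_*$.
\end{theorem}

\section{Lower Bound}\label{sec:lower}

In this section and the next, $\cF$ is tree-structured. We may assume that it contains $[L]$ and all singletons, by adding vacuous constraints $\bD_S=2\bK_x$. The receivers that obtain description $k$ then form a chain
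\begin{equation}\label{eq:chain}
\{k\}=S_0\subset S_1\subset\dots\subset S_m=[L],
\end{equation}
where $m$ depends on $k$.

Let $\bZ_1\succ\dots\succ\bZ_m\succ\bZ_{m+1}=\bo$. Let $\vy_j=\vx+\vz_j$, where $\vz_j\sim\mathcal N(\bo,\bZ_j)$ is obtained from $\vz_{j+1}$ by adding independent Gaussian noise. The $\vz_j$ are independent of all other variables. Suppose that $\vv_0,\dots,\vv_m$ are nested collections of random variables, with $\vv_0$ empty. The chain rule, applied in the order $\vy_1,\vv_1,\vy_2,\dots,\vv_m,\vy_{m+1}=\vx$, gives for any $\vu$
\begin{equation}\label{eq:identity}
I(\vu;\vx,\vv_m)=I(\vu;\vy_1)+\sum_{j=1}^mI(\vu;\vy_{j+1}|\vy_j,\vv_j)+\sum_{j=1}^m\delta_j,\qquad \delta_j:=I(\vu;\vv_j|\vy_j,\vv_{j-1}).
\end{equation}

To evaluate this expression, define
\[
g(\bE;\bZ^+,\bZ)=\frac12\log\frac{|\bE+\bZ|}{|\bE+\bZ^+|},\qquad
\lambda(\bE;\bZ^+,\bZ)=(\bE+\bZ^+)^{-1}-(\bE+\bZ)^{-1},
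\]
so that $\nabla_{\bE}\,g=-\frac12\lambda$. Suppose that all variables are jointly Gaussian, and write $\bE_j=\cov[\vx|\vv_j]$ and $\bE_j'=\cov[\vx|\vv_j,\vu]$. Then \eqref{eq:identity} reads $I(\vu;\vx,\vv_m)=\beta(\bE,\bE')+\sum_j\delta_j$, where
\begin{equation}\label{eq:beta}
\beta(\bE,\bE')=\frac12\log\frac{|\bK_x+\bZ_1|}{|\bE_0'+\bZ_1|}+\sum_{j=1}^m\big[g(\bE_j';\bZ_{j+1},\bZ_j)-g(\bE_j;\bZ_{j+1},\bZ_j)\big].
\end{equation}

For an arbitrary code and $B\subseteq[L]$, let $h_B(\bZ)=\frac1nh(\vx^n+\vz^n|C_B)$, where $\vz^n$ is independent i.i.d.\ $\mathcal N(\bo,\bZ)$ noise. We measure the departure from Gaussian behavior by
\[
\gamma_B(\bE;\bZ^+,\bZ)=h_B(\bZ)-h_B(\bZ^+)-g(\bE;\bZ^+,\bZ).
\]
Note that $\gamma_\emptyset(\bK_x;\cdot,\cdot)=0$. Apply \eqref{eq:identity} to blocks of length $n$, with $\vu=C_k$ and $\vv_j=C_{S_j\cap[k-1]}$. Drop the $\delta_j\ge0$, and use $h_{\{k\}}(\bZ_1)\le\frac12\log|2\pi e(\bP_{\{k\}}+\bZ_1)|$. For any positive definite $\bE_j,\bE_j'$ we obtain
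\begin{equation}\label{eq:lower}
\begin{split}
\tfrac1nH(C_k)\ \ge\ &\beta(\bE,\bE')+\frac12\log\frac{|\bE_0'+\bZ_1|}{|\bP_{\{k\}}+\bZ_1|}\\
&+\sum_{j=1}^m\big[\gamma_{S_j\cap[k]}(\bE_j';\bZ_{j+1},\bZ_j)-\gamma_{S_j\cap[k-1]}(\bE_j;\bZ_{j+1},\bZ_j)\big].
\end{split}
\end{equation}

The following lemma, proved in Appendix~\ref{app:ext}, controls the last line. Its second part makes no reference to the distortion attained from $C_B$.

\begin{lemma}\label{lem:ext}
Let $\bE\succ\bo$ and $\bZ\succ\bZ^+\succeq\bo$.
\begin{enumerate}
\item[(i)] $\gamma_B(\bE;\bZ^+,\bZ)\ge-\frac12\tr\big[\lambda(\bE;\bZ^+,\bZ)(\bP_B-\bE)\big]$.
\item[(ii)] Suppose that $\mu\ge\tilde\mu>0$, $\tilde\bZ\succ\tilde\bZ^+\succeq\bZ^+$, and $\mu\lambda(\bE;\bZ^+,\bZ)=\tilde\mu\lambda(\bE;\tilde\bZ^+,\tilde\bZ)$. Then $\tilde\bZ\succeq\bZ$ and
\[
\mu\,\gamma_B(\bE;\bZ^+,\bZ)\ge\tilde\mu\,\gamma_B(\bE;\tilde\bZ^+,\tilde\bZ).
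\]
\end{enumerate}
\end{lemma}

\section{Upper Bound}\label{sec:upper}

\subsection{A Penalized Gaussian Problem}

Fix $\mu_1\ge\dots\ge\mu_L>0$ and $\epsilon>0$. Consider all jointly Gaussian $(\vx,\vu_1,\dots,\vu_L)$ with nonsingular covariance, allowing the $\vu_l$ to have any finite dimensions. Put $r_k=I(\vu_k;\vx,\vu_{[k-1]})$ and $\bE_B=\cov[\vx|\vu_B]$. We minimize
\begin{equation}\label{eq:barrier}
\sum_k\mu_kr_k-\frac\epsilon2\sum_{S\in\cF}\log|\bD_S-\bE_S|\qquad\text{subject to }\bE_S\prec\bD_S\quad(S\in\cF).
\end{equation}
The constraints can be met by adding small independent noises to $\vx$.

The minimum is attained. Indeed, the estimates $\E[\vx|\vu_S]$, $S\in\cF$, use at most $N|\cF|$ linear functionals of each $\vu_l$. Keeping only a basis of these preserves every $\bE_S$ and increases no $r_k$. After padding with independent noise, we may therefore give each $\vu_l$ dimension $N|\cF|$ and identity covariance. The joint covariance then has determinant $|\bK_x|\exp(-2\sum_kr_k)$. On a sublevel set of \eqref{eq:barrier}, this determinant and all $|\bD_S-\bE_S|$ are bounded away from zero, so the set is compact.

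Fix a minimizer. From now on $r_k$ and $\bE_B$ refer to it, and we set
\[
\bL_S=\epsilon(\bD_S-\bE_S)^{-1}\succ\bo .
\]

\subsection{Adding One Description}

Choosing $\vu_k$ after $\vu_{[k-1]}$ is a problem of coding for decoders with nested side information known to the encoder. It is a version of Kaspi's problem \cite{Ka}, whose scalar Gaussian case with two decoders is solved in \cite{PDT}. The next lemma, proved in Appendix~\ref{app:step}, describes its minimizers in the notation of \eqref{eq:beta}.

\begin{lemma}\label{lem:step}
Let $(\vx,\vv_m,\vu)$ be nonsingular Gaussian, and let $\vv_0,\dots,\vv_m$ be nested subvectors of $\vv_m$, with $\vv_0$ empty. Let $\psi$ be continuously differentiable near $\bE'=(\bE_0',\dots,\bE_m')$, with partial gradients $\frac12\bL_j\succ\bo$ at $\bE'$. Suppose that $\vu$ minimizes $I(\vu;\vx,\vv_m)+\psi(\bE')$ among all such vectors, of any dimension, whose errors lie in the domain of $\psi$. Then there are $\bZ_1\succ\dots\succ\bZ_{m+1}=\bo$ with the following properties.
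\begin{enumerate}
\item[(a)] $\lambda(\bE_j';\bZ_{j+1},\bZ_j)=\bL_j$ for $1\le j\le m$. The matrix $\bO=(\bE_0'+\bZ_1)^{-1}-\bL_0$ satisfies $\bO\succeq\bo$ and $\bO(\bK_x-\bE_0')=\bo$.
\item[(b)] $I(\vu;\vx,\vv_m)=\beta(\bE,\bE')$.
\item[(c)] There is a smooth map $\Gamma$, defined near $\bE=(\bE_1,\dots,\bE_m)$, with $\Gamma(\bE)=\bE'$, such that the following holds. For any nested Gaussian side information $\tilde\vv_j$ with errors $\tilde\bE$ near $\bE$, there is an $N$-dimensional vector $\tilde\vu$, equal to a linear function of $(\vx,\tilde\vv_m)$ plus independent standard Gaussian noise, that yields errors $\Gamma(\tilde\bE)$ and satisfies $I(\tilde\vu;\vx,\tilde\vv_m)=\beta(\tilde\bE,\Gamma(\tilde\bE))$.
\item[(d)] The function $\tilde\bE\mapsto\beta(\tilde\bE,\Gamma(\tilde\bE))+\psi(\Gamma(\tilde\bE))$ has partial gradients $\frac12\lambda(\bE_j;\bZ_{j+1},\bZ_j)$ at $\bE$.
\end{enumerate}
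\end{lemma}

We apply the lemma for $k=L,L-1,\dots,1$. The \emph{state} of a Gaussian tuple $(\vu_1,\dots,\vu_k)$ is the list of matrices $\cov[\vx|\vu_{S\cap[k]}]$, with one coordinate for each $S\in\cF$ that meets $[k]$. We prove the following statement by downward induction.
\begin{quote}
There is a smooth function $\phi_k$, defined near the state of the first $k$ optimal descriptions and having partial gradients $\frac12\bL_{k,S}\succ\bo$ there, such that these descriptions minimize $\sum_{l\le k}\mu_lr_l+\phi_k(\text{state})$ among all nonsingular Gaussian $k$-tuples with state in the domain of $\phi_k$.
\end{quote}

For $k=L$, take $\phi_L$ to be the penalty in \eqref{eq:barrier}, so that $\bL_{L,S}=\bL_S$. Assume the statement for $k$. Changing $\vu_k$ affects only the coordinates $S_0,\dots,S_m$ of \eqref{eq:chain}. Thus Lemma~\ref{lem:step} applies with $\vv_j=\vu_{S_j\cap[k-1]}$, $\psi=\phi_k/\mu_k$ and $\bL_j=\bL_{k,S_j}/\mu_k$.

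By (c), any $(k-1)$-tuple with a nearby state can be extended by a $k$th description. Define $\phi_{k-1}$ to be the resulting cost: $\mu_k\beta(\tilde\bE,\Gamma(\tilde\bE))$ plus $\phi_k$ evaluated at the updated state. Here $\tilde\bE_j=\bK_x$ whenever $S_j\cap[k-1]$ is empty. By (b), this extension reproduces the optimal cost at the optimal $(k-1)$-tuple, which therefore has the required minimizing property. By (d), its gradients are
\[
\bL_{k-1,S}=\bL_{k,S}\quad(k\notin S),\qquad
\bL_{k-1,S_j}=\mu_k\lambda(\bE_{S_j\cap[k-1]};\bZ_{j+1},\bZ_j)\succ\bo .
\]
This completes the induction.

For $S=S_j$ with $j\ge1$, denote the matrices $\bZ_j$ and $\bZ_{j+1}$ found at step $k$ by $\bZ_{k,S}$ and $\bZ^+_{k,S}$. Thus $\bZ^+_{k,[L]}=\bo$, and otherwise $\bZ^+_{k,S}=\bZ_{k,S^+}$, where $S^+$ is the parent of $S$ in the tree. If $k<k'$ are consecutive elements of $S$, then $\bL_{k,S}=\bL_{k'-1,S}$ and $S\cap[k]=S\cap[k'-1]$. Hence (a) gives
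\begin{equation}\label{eq:match}
\mu_k\lambda(\bE_{S\cap[k]};\bZ^+_{k,S},\bZ_{k,S})=\bL_{k,S}=\mu_{k'}\lambda(\bE_{S\cap[k]};\bZ^+_{k',S},\bZ_{k',S}).
\end{equation}
If $k$ is the largest element of $S$, the first equality still holds, and $\bL_{k,S}=\bL_S$.

\subsection{Comparison of the Two Bounds}

\begin{proof}[Proof of Theorem~\ref{th:tree}]
We first claim that $\bZ_{k,S}\preceq\bZ_{k',S}$ and $\bZ^+_{k,S}\preceq\bZ^+_{k',S}$ whenever $k<k'$ belong to $S$. The second inequality is trivial at the root. At any other node it is the first inequality for the parent. For consecutive $k,k'$, the second inequality implies the first by \eqref{eq:match} and Lemma~\ref{lem:ext}(ii). The claim follows by transitivity and induction down the tree.

Now take any code. For each $k$, use \eqref{eq:lower} with the matrices found at step $k$, so that $\beta=r_k$. Multiply by $\mu_k$, sum over $k$, and group the terms by receiver.

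For $S=\{k\}$, concavity of $\log|\cdot|$ gives
\[
\frac12\log\frac{|\bE_0'+\bZ_1|}{|\bP_S+\bZ_1|}\ge-\frac12\tr\big[(\bL_0+\bO)(\bP_S-\bE_0')\big]\ge-\frac12\tr\big[\bL_0(\bP_S-\bE_0')\big].
\]
The second step uses $\bO\bE_0'=\bO\bK_x$ and $\bP_S\preceq\bK_x$. Here $\mu_k\bL_0=\bL_S$ and $\bE_0'=\bE_S$.

For $|S|\ge2$, the contribution is
\[
\sum_{k\in S}\mu_k\big[\gamma_{S\cap[k]}(\bE_{S\cap[k]};\bZ^+_{k,S},\bZ_{k,S})-\gamma_{S\cap[k-1]}(\bE_{S\cap[k-1]};\bZ^+_{k,S},\bZ_{k,S})\big].
\]
The subtracted term for the smallest $k$ vanishes. For consecutive $k<k'$, the added term for $k$ is at least the subtracted term for $k'$, by the claim, \eqref{eq:match} and Lemma~\ref{lem:ext}(ii). The added term for the largest $k$ is at least $-\frac12\tr[\bL_S(\bP_S-\bE_S)]$ by Lemma~\ref{lem:ext}(i). Altogether,
\[
\sum_k\frac{\mu_k}nH(C_k)\ge\sum_k\mu_kr_k-\frac12\sum_{S\in\cF}\tr\big[\bL_S(\bP_S-\bE_S)\big].
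\]
Since $\bL_S(\bD_S-\bE_S)=\epsilon\bI$, every $R\in\cR_*$ satisfies
\begin{equation}\label{eq:final}
\sum_k\mu_kR_k\ge\sum_k\mu_kr_k-\tfrac12\epsilon N|\cF|.
\end{equation}

It remains to put the minimizer in the form $\vu_l=\vx+\vw_l$. Applying Lemma~\ref{lem:step}(c) for $k=1,\dots,L$ produces $N$-dimensional descriptions with the same states and the same $r_k$. Write them as $\bG_l\vx+\vw_l'$, with $(\vw_l')_l$ nonsingular and independent of $\vx$. An arbitrarily small perturbation makes each $\bG_l$ invertible and preserves $\bE_S\prec\bD_S$. Multiplication by $\bG_l^{-1}$ then gives a feasible $\bK_w$.

For any feasible $\bK_w$, the tuple with entries $I(\vu_k;\vx,\vu_{[k-1]})$ satisfies \eqref{eq:inner}, because $\sigma(A)=\sum_{k\in A}I(\vu_k;\vx,\vu_{A\cap[k-1]})$. Its weighted sum is the objective in \eqref{eq:support}. Letting $\epsilon\to0$ in \eqref{eq:final} proves \eqref{eq:support}, and shows that $\cR_*$ and $\cR_G$ have the same minimum for all positive weights. Both sets are closed, convex and upward closed in the nonnegative orthant, so they coincide.
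\end{proof}

\section{Receivers without Tree Structure}\label{sec:general}

From here on, the source is scalar with unit variance and rates are in bits.

\subsection{Proof of Theorem~\ref{th:sharp}}

The example exploits a codeword shared by two descriptions, as in \cite{VKG,VAR}. Choose $S,T\in\cF$ and elements $a\in S\cap T$, $b\in S\setminus T$, $c\in T\setminus S$. Set $d_{\{b\}}=d_{\{c\}}=1/4$ and $d_S=d_T=1/16$, and let all other distortions be $1$. Let $R^*$ have entries $1$ at $a,b,c$ and $0$ elsewhere. This tuple is achievable by a two-layer successive refinement code: send the first layer in both $b$ and $c$, and the second in $a$.

Suppose that $R^*\in\cR_G$. Achievable tuples satisfy $R_b,R_c\ge1$ and $R(S)\ge2$. Hence $R_a+2\sum_{l\ne a}R_l\ge5$, with near equality only near $R^*$. It follows that $R^*$ is a limit of tuples satisfying \eqref{eq:inner}. The correlation matrices of the corresponding $(x,u_{[L]})$ have determinants $4^{-\sigma([L])}$, which are bounded away from zero. A subsequence thus converges to a nonsingular Gaussian law that meets the distortion constraints and has $\sigma(A)\le R^*(A)$ for all $A$.

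Let $O=[L]\setminus\{a,b,c\}$. Since $\sigma(O)=0$, the vector $u_O$ is independent of $x$. Replace $u_a,u_b,u_c$ by their residuals given $u_O$. For $A\subseteq\{a,b,c\}$, the new $\sigma(A)$ is at most the old $\sigma(A\cup O)$, hence at most $|A|$. Also $I(x;u_l)\ge1$ and $I(x;u_a,u_l)\ge2$ for $l=b,c$. Consequently, for $l=b,c$,
\[
I(x;u_l)=1,\qquad I(u_a;u_l)=0,\qquad I(u_a;x,u_l)=1 .
\]
Moreover,
\[
3\ge\sigma(\{a,b,c\})=I(x;u_b)+I(u_c;x,u_b)+I(u_a;x,u_b,u_c),
\]
so $I(u_a;x,u_b,u_c)\le1$. Thus $u_a$ is independent of $u_c$ given $(x,u_b)$, and of $u_b$ given $(x,u_c)$. By nonsingularity, $u_a$ equals $\alpha x$ plus noise independent of $(x,u_b,u_c)$. Now $0=\cov(u_a,u_b)=\alpha\cov(x,u_b)$ forces $\alpha=0$, contradicting $I(u_a;x,u_b)=1$.\qed

\subsection{An Instance Built from a Matroid}

A set function on a finite set $\cE$ is \emph{almost entropic} if it is a limit of functions $S\mapsto H(U_S)$, where $(U_e)_{e\in\cE}$ are finite-valued random variables. These functions form a closed convex cone \cite{Ye}. We use the following theorem of Yashfe \cite[Section 1]{Ya}: \emph{no algorithm decides whether the rank function of a given finite matroid is almost entropic.}

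Deleting a coloop does not affect this property. Matroids of rank at most two are representable over finite fields, and so have the property. We may therefore take a matroid $M$ on $\cE$ with no coloops and with rank $r\ge3$. Put
\[
\delta=4^{-(2r+1)},\qquad p=\delta^{-1}-1,\qquad v=\tfrac12\big(\tfrac14-\delta\big)>\tfrac19 .
\]
The descriptions are indexed by $\cE$ and five further labels $0,1,2,3,4$. Their rates are
\[
R^*_e=R^*_0=1\quad(e\in\cE),\qquad R^*_1=R^*_2=r,\qquad R^*_3=R^*_4=2r+1 .
\]
The receivers are listed below.
\begin{center}
\begin{tabular}{l|l}
$S$ & $d_S$\\\hline
$\{0\}$, and every circuit of $M$ & $1/4$\\
$\{1\}$, $\{2\}$ & $1-v$\\
$\{3\}$, $\{4\}$, $\{0,1,2\}$ & $\delta$\\
$B\cup\{e,j\}$, for $B$ a basis, $e\in(\cE\cup\{0\})\setminus B$, $j\in\{1,2\}$ & $\delta$\\
$\{1,3\}$, $\{1,4\}$ & $1/(1+2p)$\\
$\{1,3,4\}$ & $1/(1+3p)$
\end{tabular}
\end{center}
Receiver $\{0\}$ and all receivers with distortion $\delta$ are \emph{tight}, meaning that $R^*(S)=\frac12\log(1/d_S)$. Theorem~\ref{th:undec} follows from the next statement.

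\begin{proposition}\label{prop:red}
The tuple $R^*$ is achievable if and only if the rank function of $M$ is almost entropic.
\end{proposition}

The purpose of the extra descriptions is to force every circuit to decode $C_0$. Each circuit then loses one bit of entropy upon conditioning on $C_0$, while the bases lose none.

\subsection{From a Code to the Matroid}

Take a sequence of codes approaching $R^*$ and the given distortions; $o(1)$ refers to this sequence. Pass to a subsequence along which all the limits $\bar H(S)=\lim\frac1nH(C_S)$ exist. For random vectors in $\mathbb R^n$, write $\|\vs\|^2=\frac1n\E|\vs|^2$. The rate-distortion bound is
\begin{equation}\label{eq:rd}
\Phi_S=1-\|\hat\vx_S\|^2\ge4^{-H(C_S)/n}.
\end{equation}
Together with subadditivity, it shows that
\begin{equation}\label{eq:indep}
\bar H(S')=R^*(S')\quad\text{for every subset $S'$ of a tight receiver.}
\end{equation}
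Fix a circuit $A$. Choose $e\in A$ and a basis $B\supseteq A\setminus\{e\}$. Set $T=\{0,1,2\}$, $T'=B\cup\{e,1\}$ and $V=T\cup T'$.

\medskip\noindent{\bf Step 1: $\bar H(V)=2r+1$.}
For $s>0$, let $\vy=\sqrt s\,\vx^n+\vz^n$, with $\vz^n$ independent and standard Gaussian. The function $f(S)=\frac1nH(C_S|\vy)$ is monotone and submodular. The conditional entropy power inequality and the Gaussian maximum entropy bound give
\[
\frac12\log\frac{1+s}{1+s\Phi_S}\le\frac1nI(C_S;\vy)\le\frac12\log\frac{1+s}{1+s\,4^{-H(C_S)/n}} .
\]
Put $\kappa(q)=\frac12\log(1+\frac q{1+s})$. The upper bound implies $f(S)\ge\kappa(4^{\bar H(S)}-1)-o(1)$ for every $S$. In particular, $f(S)\ge\kappa(1/d_S-1)-o(1)$ for each receiver. The lower bound implies $f(S)\le\kappa(p)+o(1)$ for $S=T,T',\{3\},\{4\}$, since these are tight. As $1\in T\cap T'$, we have for $l=3,4$
\[
f(V\cup\{l\})\le f(T\cup\{l\})+f(T'\cup\{l\})-f(\{1,l\})\le4\kappa(p)-\kappa(2p)+o(1).
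\]
Furthermore, $f(V)\le f(V\cup\{3\})+f(V\cup\{4\})-f(\{1,3,4\})$. Therefore
\[
\kappa\big(4^{\bar H(V)}-1\big)\le8\kappa(p)-2\kappa(2p)-\kappa(3p).
\]
Divide by $\kappa(1)$ and let $s\to\infty$. This gives $4^{\bar H(V)}-1\le p$, that is, $\bar H(V)\le2r+1$. The reverse inequality holds because $V\supseteq T$.

\medskip\noindent{\bf Step 2: $\hat\vx_0$ can be estimated from $C_A$.}
For any description $j$ and any set $S$,
\begin{equation}\label{eq:subg}
\big\|\E[\hat\vx_j|C_S]\big\|^2\le\tfrac2nI(C_j;C_S).
\end{equation}
Indeed, Jensen's inequality gives $\E\exp(\va^t\hat\vx_j)\le\exp(|\va|^2/2)$ for all $\va$. Taking $\va=\E[\hat\vx_j|C_S=c]$ in the Donsker--Varadhan inequality gives $\frac12|\va|^2\le D(P_{C_j|C_S=c}\|P_{C_j})$. Averaging over $c$ proves \eqref{eq:subg}.

By \eqref{eq:indep} and \eqref{eq:subg}, the inner products between $\hat\vx_0,\hat\vx_1,\hat\vx_2$ are $o(1)$. Each of these vectors is a conditional expectation of $\hat\vx_V$. Using Step 1, \eqref{eq:rd} and the individual constraints, we get
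\[
\|\hat\vx_V-\hat\vx_0-\hat\vx_1-\hat\vx_2\|^2=\|\hat\vx_V\|^2-\sum_{j=0}^2\|\hat\vx_j\|^2+o(1)\le(1-\delta)-\big(\tfrac34+2v\big)+o(1)=o(1).
\]
For $j=1,2$, the set $A\cup\{j\}$ lies in the tight receiver $B\cup\{e,j\}$. Thus $\|\E[\hat\vx_j|C_A]\|=o(1)$ by \eqref{eq:indep} and \eqref{eq:subg}. Since $A\subseteq V$, conditioning on $C_A$ yields $\|\hat\vx_A-\E[\hat\vx_0|C_A]\|=o(1)$. But $\|\hat\vx_A\|^2\ge\frac34-o(1)$ by the circuit constraint, and $\|\hat\vx_0\|^2\le\frac34+o(1)$ by \eqref{eq:rd}. Hence
\begin{equation}\label{eq:close}
\|\hat\vx_0-\E[\hat\vx_0|C_A]\|^2=\|\hat\vx_0\|^2-\|\E[\hat\vx_0|C_A]\|^2=o(1).
\end{equation}

\medskip\noindent{\bf Step 3: $C_A$ asymptotically determines $C_0$.}
Let $\vs$ be $\hat\vx_0$ plus independent white Gaussian noise of variance $\tau>0$. Then
\[
H(C_0|C_A)\le H(C_0|\vs)+I(C_0;\vs|C_A).
\]
By \eqref{eq:close} and the maximum entropy bound, $\frac1nI(C_0;\vs|C_A)=o(1)$. Also $I(C_0;\vs)\ge I(\vx^n;\vs)\ge-\frac n2\log(\Phi_{\{0\}}+\tau)$, so $\frac1nH(C_0|\vs)\le\frac12\log(1+4\tau)+o(1)$. Letting $\tau\to0$ gives $\bar H(A\cup\{0\})=\bar H(A)\le|A|$.

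\medskip\noindent{\bf Step 4: the rank function.}
For $S\subseteq\cE$, put $\rho(S)=\lim\frac1nH(C_S|C_0)$. A conditional entropy function is an average of entropy functions, so $\rho$ is almost entropic. By \eqref{eq:indep}, applied to the receivers $B\cup\{0,1\}$, we have $\rho(I)=|I|$ for every independent set $I$. By Step 3, $\rho(A)\le|A|-1=\rho(A\setminus\{e\})$ for every circuit $A$ and every $e\in A$. Let $I$ be a maximal independent subset of $S$. Each $e\in S\setminus I$ lies in a circuit contained in $I\cup\{e\}$, so submodularity gives $\rho(S)=\rho(I)=\rk(S)$. This proves the ``only if'' part of Proposition~\ref{prop:red}.

\subsection{From the Matroid to a Code}

We use the likelihood encoder \cite{SCP} with the following standard resolvability statement (cf.\ \cite{St}). Appendix~\ref{app:soft} contains a proof.

\begin{lemma}\label{lem:soft}
Let $v_j>0$ with $\sum_jv_j<1$. For each $j$, draw $2^{\lceil nR_j\rceil}$ independent codewords $\vw_j(c)$ with i.i.d.\ $\mathcal N(0,v_j)$ entries. Form $\sum_j\vw_j(C_j)+\vn$, where the indices $C_j$ are independent and uniform, and $\vn$ is white Gaussian noise of variance $1-\sum_jv_j$. Suppose that
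\[
R(J)>-\tfrac12\log\Big(1-\sum_{j\in J}v_j\Big)\qquad\text{for all nonempty }J.
\]
Then the law of this sum given the codebooks approaches $\mathcal N(\bo,\bI)$ in expected total variation as $n\to\infty$.
\end{lemma}

Call the model in the lemma \emph{ideal}. An encoder that draws the indices from their posterior in the ideal model, given the actual source sequence, reproduces the ideal joint law of codebooks, indices and source up to vanishing total variation.

Assume that $\rk$ is almost entropic, and fix a small $\eta>0$.

\medskip\noindent{\bf Descriptions $0,\dots,4$.}
Apply the lemma with variances $(v_0,v_1,v_2)=(\frac34,v,v)$ and rates $R_j^*+\eta$. The conditions for $J=\{0\}$ and $J=\{0,1,2\}$ hold by tightness. Every other nonempty $J$ has $R(J)>3$ and $1-\sum_{j\in J}v_j>1/9$, so its condition also holds. In the ideal model, therefore,
\[
\vx^n=\vw_0(C_0)+\vw_1(C_1)+\vw_2(C_2)+\vn,
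\]
where $\vn$ has variance $\delta$. This serves receivers $\{0\},\{1\},\{2\}$ and $\{0,1,2\}$.

For $l=3,4$, apply the lemma separately, with one codebook of variance $1-\delta$ and rate $2r+1+\eta$, and with independent encoder randomness. After averaging over these two codebooks, we may treat $\vw_l(C_l)/(1-\delta)$ as $\vx^n+\vz_l$, where $\vz_3,\vz_4$ are independent white Gaussian noises of variance $1/p$. The error in total variation again vanishes. Receivers $\{3\}$ and $\{4\}$ attain distortion $\delta$.

Receiver $\{1,l\}$ subtracts $\vw_1(C_1)$ from $\vx^n+\vz_l$. It then sees a Gaussian multiple access channel with inputs $\vw_0,\vw_2$ and noise variance $\nu=\delta+1/p\le3\delta$. Since $v_0/\nu>v/\nu>4^{2r+1}/27>4^{r+1}$, it decodes $C_0$ and $C_2$ for small $\eta$, by the random coding theorem for that channel \cite{CT}. It now has an estimate with error variance $\delta=1/(1+p)$, and an observation with independent noise of variance $1/p$. Linear combination gives distortion $1/(1+2p)$. In the same way, receiver $\{1,3,4\}$ attains $1/(1+3p)$.

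\medskip\noindent{\bf Descriptions in $\cE$.}
Choose finite-valued $(U_e)_{e\in\cE}$ such that $|H(U_S)-(1+5\eta)\rk(S)|<\eta$ for all $S$. Regard $C_1,C_2$ as bit strings, and let $K=C_1\oplus C_2$. For each value of $K$, independently draw $n$ i.i.d.\ copies $U_\cE^n(K)$ of $U_\cE$. Let $\iota_e$ map sequences $U_e^n$ to strings of $\lceil n(1+6\eta)\rceil$ bits, injectively on the typical sequences. Let $\pi_e(c)$, for $e\in\cE$ and each value $c$ of $C_0$, be independent uniform strings of that length. Send
\[
C_e=\iota_e\big(U_e^n(K)\big)\oplus\pi_e(C_0).
\]

For a circuit $A$, the tuple $(\iota_e(U_e^n(K)))_{e\in A}$ lies with high probability in a fixed set of size at most $2^{n[(1+5\eta)(|A|-1)+\eta]}$. The receiver searches for $c$ such that $(C_e\oplus\pi_e(c))_{e\in A}$ lies in this set. For $c\ne C_0$ this tuple is uniform. The expected number of false candidates therefore has exponent at most
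\[
(1+\eta)+(1+5\eta)(|A|-1)+\eta-(1+6\eta)|A|<0 .
\]
Thus the receiver decodes $C_0$ and attains distortion $1/4$.

Receiver $B\cup\{e,j\}$ also knows $C_0$, because either $e=0$ or $B\cup\{e\}$ contains a circuit. It removes the $\pi$'s and recovers $U_B^n(K)$. Since $H(U_B)>r+\eta$, this identifies $K$ with high probability. Together with $C_j$, it yields both $C_1$ and $C_2$, and hence distortion $\delta$.

\medskip
We have shown that every receiver's squared error per letter converges in probability to $d_S$. As there are finitely many receivers, some sequence of realizations of the codebooks and encoder randomness retains this property for all of them. Replace any reconstruction of squared length above $2n$ by zero. The errors are then uniformly integrable, so the expected distortions converge too. Each rate exceeds $R^*_l$ by at most $6\eta+o(1)$. Letting $\eta\to0$ completes the proof of Proposition~\ref{prop:red} and Theorem~\ref{th:undec}.\qed

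\section{Discussions}\label{sec:disc}

Theorem~\ref{th:tree} describes the rate region as the closed convex hull of a set defined by determinant inequalities. Theorem~\ref{th:undec} leads to a precise obstruction to all descriptions of this type, however many auxiliary Gaussian variables they use.

\begin{corollary}
No algorithm can produce, from each scalar instance with rational distortions, a finite system of polynomial inequalities with rational coefficients in $4^{R_1},\dots,4^{R_L}$ and auxiliary real variables, such that $\cR_*$ is the closed convex hull of the resulting rate tuples.
\end{corollary}

\begin{proof}
In the instance of Proposition~\ref{prop:red}, consider the equations $R(S)=\frac12\log(1/d_S)$ for the tight receivers. They fix $R_0,R_3,R_4$. Comparing $j=1$ with $j=2$ gives $R_1=R_2=r$. Comparing $e$ with $0$ gives $R_e=1$, since $M$ has no coloops. So $R^*$ is their only solution.

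The sum of $R(S)-\frac12\log(1/d_S)$ over the tight receivers is therefore an affine function that, on $\cR_*$, is nonnegative and is small only near $R^*$. If $\cR_*$ is the closed convex hull of a set, it follows that $R^*\in\cR_*$ exactly when $R^*$ is in the closure of that set. For a set of the stated form, the Tarski--Seidenberg theorem decides this question, contradicting Proposition~\ref{prop:red} and \cite{Ya}.
\end{proof}

In Theorem~\ref{th:undec} the number of descriptions is part of the input, and the question is exact membership. We do not determine the region for three descriptions with all seven receivers. Nor do we decide whether the general region can be approximated algorithmically to any given accuracy.

\appendix
\section{Proof of Lemma~\ref{lem:ext}}\label{app:ext}

The argument uses a path of Gaussian perturbations, as in \cite{LV}. The monotonicity it needs is a form of the Fisher information inequality, related to the crossing properties in \cite{BPPS}.

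For $\bZ\succ\bo$, let $\vrho$ be the score (the gradient of the log density) of $\vy^n=\vx^n+\vz^n$ given $C_B$. Define
\[
\bJ(\bZ)=\frac1n\sum_i\E\,\vrho[i]\vrho[i]^t,\qquad\bW=\bE+\bZ,\qquad\bG(\bZ)=\bW-\bW\bJ(\bZ)\bW .
\]
De Bruijn's identity \cite{PV} states that $\nabla h_B=\frac12\bJ$. We need two facts about $\bG$.

First, $\bG(\bZ)\preceq\bP_B-\bE$. Integration by parts gives $\E\,\vrho[i](\vy[i]-\hat\vx_B[i])^t=-\bI$. Hence the average second moment matrix of $\bW\vrho[i]+\vy[i]-\hat\vx_B[i]$ is $\bW\bJ\bW-2\bW+\bP_B+\bZ$, which must be positive semidefinite.

Second, $\bG$ is nondecreasing in the semidefinite order. Add independent i.i.d.\ $\mathcal N(\bo,\bQ)$ noise $\vq^n$ to $\vy^n$. The new score $\vrho'$ satisfies
\[
\vrho'[i]=\E\big[\vrho[i]\,\big|\,\vy^n+\vq^n,C_B\big],\qquad\bQ\vrho'[i]=-\E\big[\vq[i]\,\big|\,\vy^n+\vq^n,C_B\big].
\]
Thus $(\bW+\bQ)\vrho'[i]$ is a conditional expectation of $\bW\vrho[i]-\vq[i]$. It follows that
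\[
(\bW+\bQ)\bJ(\bZ+\bQ)(\bW+\bQ)\preceq\bW\bJ(\bZ)\bW+\bQ,
\]
which says that $\bG(\bZ+\bQ)\succeq\bG(\bZ)$.

Now put $\bL=\lambda(\bE;\bZ^+,\bZ)\succ\bo$, and join $\bZ^+$ to $\bZ$ by the path
\[
(\bE+\bZ(\theta))^{-1}=(\bE+\bZ^+)^{-1}-\theta\bL,\qquad0\le\theta\le1 .
\]
For $\theta>0$ we have $\bZ(\theta)\succ\bo$ and $\frac d{d\theta}\bZ(\theta)=\bW\bL\bW$. The derivative of $h_B(\bZ(\theta))-\frac12\log|\bW|$ is therefore $-\frac12\tr[\bL\bG(\bZ(\theta))]$. Also $h_B(\bZ(\theta))$ is continuous at $\theta=0$, even when $\bZ^+$ is singular, by data processing and lower semicontinuity of $I(C_B;\vx^n+\vz^n)$. Hence
\[
\gamma_B(\bE;\bZ^+,\bZ)=-\frac12\int_0^1\tr\big[\bL\,\bG(\bZ(\theta))\big]\,d\theta .
\]
The first fact gives (i). In (ii), the corresponding matrix for the second path is $\tilde\bL=(\mu/\tilde\mu)\bL\succeq\bL$. Together with $\tilde\bZ^+\succeq\bZ^+$, this gives $\tilde\bZ(\theta)\succeq\bZ(\theta)$ for every $\theta$. The second fact and $\mu\bL=\tilde\mu\tilde\bL$ now prove (ii).\qed

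\section{Proof of Lemma~\ref{lem:step}}\label{app:step}

After an invertible transformation of $\vu$, write $\vu=\vs+\vn$, where $\vs$ is linear in $(\vx,\vv_m)$ and $\vn$ is independent standard Gaussian noise.

\medskip\noindent{\bf Construction of the $\bZ_j$.}
Let $\vxi_j=\vx-\E[\vx|\vv_j,\vu]$ and $\vxi_{m+1}=\bo$. The increments $\veta_j=\vxi_{j-1}-\vxi_j$ are independent of one another and of $\vu$, and $\veta_j$ is independent of $\vxi_j$. For a scalar linear function $w$ of the $\veta_j$, put $\vc_j=\cov(\vxi_j,w)$.

Adjoin to $\vu$ the coordinate $\sqrt\tau\,w+n'$, with $n'$ independent standard noise. The mutual information increases by $\frac\tau2\var w+O(\tau^2)$, and $\bE_j'$ decreases by $\tau\vc_j\vc_j^t+O(\tau^2)$. Minimality gives
\begin{equation}\label{eq:first}
\var w\ge\sum_{j=0}^m\vc_j^t\bL_j\vc_j .
\end{equation}

Starting from $\bZ_{m+1}=\bo$, we construct the $\bZ_j$ by downward induction, together with the following property at level $j$. For every $\vc\in\mathbb R^N$ there is a linear function $w$ of $\veta_{j+1},\dots,\veta_{m+1}$ with $\vc_0=\dots=\vc_j=\vc$ and
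\begin{equation}\label{eq:riccati}
\var w-\sum_{i>j}\vc_i^t\bL_i\vc_i=\vc^t(\bE_j'+\bZ_{j+1})^{-1}\vc .
\end{equation}
For $j=m$, take $w=\vc^t(\bE_m')^{-1}\vxi_m$. At level $j$, \eqref{eq:first} and \eqref{eq:riccati} imply
\[
(\bE_j'+\bZ_{j+1})^{-1}\succeq\bL_0+\dots+\bL_j .
\]
For $j\ge1$, we may thus define $\bZ_j\succ\bZ_{j+1}$ by $(\bE_j'+\bZ_j)^{-1}=(\bE_j'+\bZ_{j+1})^{-1}-\bL_j$.

To pass to level $j-1$, put $\va=(\bE_{j-1}'+\bZ_j)^{-1}\vc$. Let $\tilde w$ be the level $j$ function for the vector $(\bE_j'+\bZ_j)\va$, and take $w=\va^t\veta_j+\tilde w$. Since $\veta_j$ has covariance $\bE_{j-1}'-\bE_j'$, we get $\vc_0=\dots=\vc_{j-1}=\vc$. The left side of \eqref{eq:riccati} at level $j-1$ equals
\[
\va^t(\bE_{j-1}'-\bE_j')\va+\va^t(\bE_j'+\bZ_j)\va=\vc^t(\bE_{j-1}'+\bZ_j)^{-1}\vc,
\]
as required. At level $0$ we obtain $\bO\succeq\bo$.

\medskip\noindent{\bf Parts (a) and (b).}
Keep the $\bZ_j$ fixed and replace $\vu$ by $\vs+\sqrt\tau\,\vn$. The objective equals $\beta+\psi+\sum_j\delta_j$. By construction, at $\tau=1$ the gradient of $\beta+\psi$ vanishes in $\bE_j'$ for $j\ge1$, and equals $-\frac12\bO$ in $\bE_0'$. Put $\bB_0=\cov(\vs,\vx)$. Then
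\[
\bE_0'=\bK_x-\bB_0^t(\cov\vs+\tau\bI)^{-1}\bB_0,\qquad\delta_j=\frac12\log\frac{|\bS_j+\tau\bI|}{|\bS_j'+\tau\bI|},
\]
where $\bS_j=\cov[\vs|\vy_j,\vv_{j-1}]\succeq\bS_j'=\cov[\vs|\vy_j,\vv_j]$. Stationarity at $\tau=1$ gives
\[
0=-\tr\big[\bO\bB_0^t(\cov\vs+\bI)^{-2}\bB_0\big]+\sum_{j=1}^m\tr\big[(\bS_j+\bI)^{-1}-(\bS_j'+\bI)^{-1}\big].
\]
Every term is nonpositive, so all vanish. Hence $\bB_0\bO=\bo$ and $\delta_j=0$ for all $j$. This proves (a) and (b).

\medskip\noindent{\bf Part (c).}
Let $\ve_j=\vx-\E[\vx|\vv_j]$, with $\ve_{m+1}=\bo$, $\bE_0=\bK_x$ and $\bE_{m+1}=\bo$. Let $\vs_j=\vs-\E[\vs|\vv_j]$ and $\bB_j=\cov(\vs_j,\ve_j)$. Since $\vs$ is linear in $(\vx,\vv_m)$, we have $\vs_m=\bH_{m+1}\ve_m$ for some matrix $\bH_{m+1}$. For $1\le j\le m$,
\[
\E[\vs|\vy_j,\vv_j]=\E[\vs|\vv_j]+\bH_j(\ve_j+\vz_j),\qquad\bH_j:=\bB_j(\bE_j+\bZ_j)^{-1}.
\]
The condition $\delta_j=0$ says that this expression has the form $\E[\vs|\vv_{j-1}]+\bH'(\ve_{j-1}+\vz_j)$. Comparing coefficients of $\vz_j$ forces $\bH'=\bH_j$. Thus
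\begin{equation}\label{eq:equiv}
\delta_j=0\quad\Longleftrightarrow\quad\vs_{j-1}-\vs_j=\bH_j(\ve_{j-1}-\ve_j).
\end{equation}
The increments $\ve_{j-1}-\ve_j$ are independent, with covariances $\bE_{j-1}-\bE_j$. Downward induction now gives $\bB_j=\bH_{j+1}(\bE_j+\bZ_{j+1})$ for $0\le j\le m$, and
\begin{equation}\label{eq:rule}
\vu=\sum_{j=1}^{m+1}\bH_j(\ve_{j-1}-\ve_j)+\vn,\qquad\bH_j=\bH_{j+1}(\bE_j+\bZ_{j+1})(\bE_j+\bZ_j)^{-1}.
\end{equation}

For other side information $\tilde\vv_j$, define $\tilde\vu$ by \eqref{eq:rule}, using $\tilde\ve_j$ and $\tilde\bE_j$ but the same $\bH_{m+1}$ and $\bZ_j$. The same induction gives $\tilde\bB_j=\tilde\bH_{j+1}(\tilde\bE_j+\bZ_{j+1})$, which equals $\tilde\bH_j(\tilde\bE_j+\bZ_j)$ for $j\ge1$. By \eqref{eq:equiv}, all the $\delta_j$ vanish for $\tilde\vu$ as well. Its mutual information is therefore $\beta(\tilde\bE,\tilde\bE')$, where
\begin{equation}\label{eq:Gamma}
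\tilde\bE_j'=\tilde\bE_j-\tilde\bB_j^t\Big(\bI+\sum_{i=j+1}^{m+1}\tilde\bH_i(\tilde\bE_{i-1}-\tilde\bE_i)\tilde\bH_i^t\Big)^{-1}\tilde\bB_j,\qquad0\le j\le m.
\end{equation}
These rational expressions define $\Gamma$ on a full neighborhood of $\bE$ in the space of tuples of symmetric matrices.

Every $\tilde\bH_i$ has the left factor $\bH=\bH_{m+1}$. The identity $\bH^t(\bI+\bH\bQ\bH^t)^{-1}\bH=(\bI+\bH^t\bH\bQ)^{-1}\bH^t\bH$ shows that $\Gamma$ depends on $\bH$ only through $\bH^t\bH$. Replacing $\bH$ by the $N\times N$ matrix $(\bH^t\bH)^{1/2}$ makes $\tilde\vu$ an $N$-dimensional vector.

\medskip\noindent{\bf Part (d).}
By \eqref{eq:beta} and the gradients computed above, the differential at $\bE$ is
\[
\frac12\sum_{j=1}^m\tr\big[\lambda(\bE_j;\bZ_{j+1},\bZ_j)\,d\tilde\bE_j\big]-\frac12\tr\big[\bO\,d\tilde\bE_0'\big].
\]
By \eqref{eq:Gamma}, each term of $d\tilde\bE_0'$ has either a left factor $\bB_0^t$ or a right factor $\bB_0$. Since $\bB_0\bO=\bo$, the last trace vanishes.\qed

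\section{Proof of Lemma~\ref{lem:soft}}\label{app:soft}

Let $\ell_J(\vw,\vx)=p(\vx|\vw_J)/p(\vx)$ in the i.i.d.\ Gaussian model, and write $\ell$ when $J$ is the full index set. Put $I_J=-\frac12\log(1-\sum_{j\in J}v_j)$, and choose $\zeta>0$ with $I_J+\zeta<R(J)$ for all nonempty $J$. Let $\mathcal T$ be the set on which $\ell_J\le2^{n(I_J+\zeta)}$ for all such $J$.

Given the codebooks, the output density divided by $p(\vx)$ is the average of $\ell(\vw(c),\vx)$ over all index tuples $c$. The part of this average coming from outside $\mathcal T$ has vanishing mean under $p(\vx)$ and the codebook law, by the law of large numbers.

For the remaining part, fix $\vx$ and consider two tuples that agree exactly on $J$. If $J$ is empty, their terms are independent. Otherwise the expected product of their terms is
\[
\E\big[(\E[\ell\,1_{\mathcal T}|\vw_J])^2\big]\le2^{n(I_J+\zeta)}\,\E\,\ell_J=2^{n(I_J+\zeta)},
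\]
and at most a fraction $2^{-nR(J)}$ of all pairs is of this kind. The variance therefore tends to zero uniformly in $\vx$. Thus the density ratio tends to $1$ in $L^1$, as claimed.\qed

\end{document}
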